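\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BR}{\mathbb R}
\newcommand{\CA}{\mathcal A}\newcommand{\CE}{\mathcal E}\newcommand{\CL}{\mathcal L}\newcommand{\CP}{\mathcal P}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\JL}{\mathrm{JL}}
\newcommand{\As}{\mathrm{As}}\newcommand{\Sym}{\mathrm{Sym}}\newcommand{\diag}{\mathrm{diag}}
\newcommand{\trd}{\mathrm{Trd}}\newcommand{\e}{\epsilon}\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\mathrm{Re}\,}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fct}[thm]{Fact}
\numberwithin{equation}{section}

\begin{document}
\title{Trilinear periods and root numbers for inner forms of $\GL_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=\GL_m(D)$ be an inner form of $\GL_{2n}$ over a $p$-adic field $F$. Each tempered representation $\tau$ of $\GL_2(F)$ gives rise to a Speh representation $\Sigma(\tau)$ of $G$. For $\pi$ a discrete series representation of $G$, we prove that $\pi\otimes\Sigma(\tau_1)\otimes\Sigma(\tau_2)$ has at most one invariant linear form up to scaling. It has one if and only if the Langlands parameter of $\pi$ is symplectic with similitude $(\omega_{\tau_1}\omega_{\tau_2})^{-1}$ and the root number of $\pi\times\tau_1\times\tau_2$ is $(-1)^m$. The same holds when the pair $(\tau_1,\tau_2)$ is replaced by a representation of $\GL_2$ over a quadratic extension. Over number fields, for inner forms split at infinity, we characterize the non vanishing of the corresponding period integral by the central value $L(1/2,\Pi\times\tau_1\times\tau_2)$, a pole of the exterior square $L$-function, and local root numbers. For $n=1$ these are theorems of Prasad and of Harris and Kudla.
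\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a reductive group over a local field $F$, and let $\pi_1,\pi_2,\pi_3$ be irreducible representations of $G$. In general the space of invariant linear forms on $\pi_1\otimes\pi_2\otimes\pi_3$ is very large. The inner forms of $\GL_2$ are the classical exception. For them Prasad proved that this space is at most a line, and that a root number decides whether it is zero. Harris and Kudla then proved Jacquet's conjecture, which relates the global trilinear period to the central value of the triple product $L$-function. We extend both results to inner forms of $\GL_{2n}$, two of the three representations being Speh representations.

The setting is the following. Let $G=\GL_m(D)$, where $D$ is a central division $F$-algebra of dimension $d^2$ and $md=2n$. Let $E$ be either $F\times F$ or a quadratic extension of $F$, with quadratic character $\eta$. An irreducible tempered representation $\tau$ of $\GL_2(E)$ defines a Speh representation of $\GL_{2n}(E)$. We denote by $\Sigma(\tau)$ its transfer to $\GL_m(D\otimes_FE)$, which is irreducible or zero. Put $\omega=\omega_\tau^{-1}|_{F^\times}$, and let $\As(\tau)$ be the four dimensional Asai parameter of $\tau$. Thus for $E=F\times F$ we have
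\[\Sigma(\tau)=\Sigma(\tau_1)\otimes\Sigma(\tau_2),\qquad \As(\tau)=\phi_{\tau_1}\otimes\phi_{\tau_2},\qquad \eta=1.\]
The local result is the following (see Theorem \ref{thm disc}, and Section \ref{sec prelim} for the notation).

\begin{thm}\label{thm local}
Suppose that $F$ is $p$-adic, and let $\pi$ be a discrete series representation of $G$. Then:
\begin{enumerate}
\item The space $\Hom_G(\pi\otimes\Sigma(\tau),\BC)$ has dimension at most one.
\item It is nonzero if and only if $\phi_\pi$ is symplectic with similitude $\omega$ and
\[\eta(-1)^n\,\e(1/2,\phi_\pi\otimes\As(\tau))=(-1)^m.\]
\end{enumerate}
\end{thm}

There is no restriction on $p$ or on $D$. For example, let $m=1$, let $\phi_1,\phi_2$ be irreducible two dimensional representations of the Weil group, and let $S_n$ be the $n$-dimensional irreducible representation of $\mathrm{SL}_2(\BC)$. The theorem then decomposes the tensor product of the representations of $D^\times$ with parameters $\phi_1\otimes S_n$ and $\phi_2\otimes S_n$. This product is multiplicity free. Its constituents are the representations whose parameter $\phi$ is symplectic with similitude $\det\phi_1\det\phi_2$ and satisfies $\e(1/2,\phi^\vee\otimes\phi_1\otimes\phi_2)=-1$.

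For the global result, let $k$ be a number field with adele ring $\BA$, let $E$ be a quadratic \'etale $k$-algebra, and let $\tau$ be a unitary cuspidal automorphic representation of $\GL_2(\BA_E)$. Let $\CA$ be a central simple $k$-algebra of degree $2n$ which splits at the Archimedean places, and let $G=\CA^\times$. Now $\Sigma(\tau)$ is a discrete automorphic representation of $G(\BA_E)$, or zero.

\begin{thm}\label{thm global}
Let $\Pi$ be a cuspidal automorphic representation of $G(\BA)$ with central character $\omega^n$ and cuspidal Jacquet-Langlands transfer. The period
\[\CP(\varphi_0\otimes\varphi)=\int_{\BA^\times G(k)\backslash G(\BA)}\varphi_0(g)\varphi(g)\,dg\]
is nonzero on $\Pi\otimes\Sigma(\tau)$ if and only if the following three conditions hold.
\begin{enumerate}
\item $L(s,\Pi,\wedge^2\otimes\omega^{-1})$ has a pole at $s=1$.
\item The complete $L$-function $L(s,\Pi\times\As(\tau))$ does not vanish at $s=1/2$.
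\item At each place $v$, write $\Pi_v=\pi_1\times\dots\times\pi_r$ with $\pi_i$ a discrete series representation of $\GL_{m_i}(D_v)$. Whenever $\phi_{\pi_i}$ is symplectic with similitude $\omega_v$, of dimension $2n_i$, one has
$\eta_v(-1)^{n_i}\e(1/2,\phi_{\pi_i}\otimes\As(\tau_v))=(-1)^{m_i}$.
\end{enumerate}
\end{thm}

The proof also expresses $\CP\otimes\CP$ as a product of $L$-values and local linear forms, see \eqref{eq formula}.

For $n=1$, Theorem \ref{thm local} is due to Prasad (\cite{P1}, \cite{P2}, completed in \cite{PSP}). Theorem \ref{thm global} is then contained in \cite{HK} and \cite{PSP}, and was refined in \cite{I}. We know of no earlier statement of either theorem for $n>1$. The closest results in higher rank concern linear periods, which appear here as a degenerate case. If $\tau=\chi_1\times\chi_2$ is a principal series, then $\Sigma(\tau)$ lives on a Grassmannian whose open $G$-orbit is $H\backslash G$, where $H$ is the centralizer of $E$. The criterion of Theorem \ref{thm local} then becomes the one predicted by Prasad and Takloo-Bighash \cite{PTB} for the character $(\chi_1\overline{\chi_2})^{-1}$ of $H$, the bar denoting Galois conjugation. For the trivial character of $H$, this prediction is established in \cite{X}, \cite{Se}, \cite{SX} and \cite{Mat2}, the sign of the period is computed in \cite{ALMSY}, and the global criterion is proved in \cite{MOY}. Our theorems stand to these results as Prasad's theorem stands to that of Tunnell and Saito. In the main case, that of cuspidal $\tau$, there is no subgroup $H$ to work with.

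Two restrictions should be noted. Locally, we decide distinction only for discrete series representations. Globally, we require $\CA$ to split at infinity, because the uniqueness in Proposition \ref{prop shalika} is not available to us over the Hamilton quaternions.

We study a Rankin-Selberg integral $Z_\pi(s)$ on $\GL_{2m}(D)$, which pairs a representation induced from $\pi\otimes\pi^\vee\omega$ with the Shalika model of a Speh representation. When $\pi$ is a character and $D$ and $E$ are split, this is an integral of the type studied by Lapid and Mao \cite{LM}, and we borrow their change of models. We compute the gamma factor of $Z_\pi(s)$ by a global argument, as is done for intertwining periods in \cite{Mat1} and \cite{MOY}. Its sign at $s=0$ tells whether $Z_\pi(s)$ has a pole there; this principle is due to Matringe \cite{Mat2}. A pole produces a trilinear form. The converse and multiplicity one both come from an identity on $\GL_{3m}(D)$, Proposition \ref{prop three}, which appears to be new. The global argument uses a Maass-Selberg relation, following \cite{JLR} and \cite{MOY}. Condition (3) is the analogue of the compatibility condition found in \cite{MOY}.

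The paper is divided as follows. Section \ref{sec prelim} collects facts on intertwining operators, Speh representations and root numbers. Section \ref{sec zeta} defines the integrals and relates them to parabolic induction. Section \ref{sec fe} proves their functional equation. Theorem \ref{thm local} is proved in Section \ref{sec disc} and Theorem \ref{thm global} in Section \ref{sec global}.

\section{Notations and preliminary results}\label{sec prelim}

\subsection{Groups and parameters}

Let $F$ be a local field of characteristic zero with a non trivial character $\psi$. When $F$ is Archimedean we assume $D=F$. In that case representations are of Casselman-Wallach type, linear forms are continuous and tensor products are completed. Write $E=F[\iota]$ with $\iota$ of trace zero, and put
\[\kappa=\iota^2,\qquad \psi_E(x)=\psi(\mathrm{tr}_{E/F}(\iota x)).\]
Then $F$ is its own orthogonal for the pairing $\psi_E(xy)$.

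If $W$ is a right $D$-vector space of dimension $m$, we put $G_W=\GL_D(W)$ and call $N=md$ the degree of $W$. A tilde over a group denotes its $E$-points. If $V=V_1\oplus V_2$, we view $\Hom_D(V_2,V_1)$ as a subgroup of $G_V$ through $x\mapsto1+x$. Characters of $F^\times$ are viewed on $G_W$ through the reduced norm, and $\nu$ is the one given by the absolute value. We write $\times$ for normalized induction and $\pi[s]$ for $\nu^s\pi$, and similarly over $E$. Discrete series means essentially square integrable. The exponent of such a representation $\pi$ is the real number $e$ such that $\pi[-e]$ is unitary. The symbol $\doteq$ means equality up to a positive constant independent of $s$ and of the vectors involved.

The representation $\tau$ of $\GL_2(E)$ is always of one of two kinds. Either $F$ is $p$-adic and $\tau$ is tempered, or $(F,E,\tau)$ is the localization of global data as in Theorem \ref{thm global}. In the second case we say that $\tau$ is \emph{automorphic}. In both cases the Langlands exponents of $\tau$ lie in $(-1/4,1/4)$, by \cite{BB}. The parameter $\As(\tau)$ is orthogonal with similitude $\omega^{-1}$ and has determinant $\omega^{-2}\eta$. We put
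\[\pi^*=\pi^\vee\otimes\omega,\qquad \phi^+=\Sym^2\phi\otimes\omega^{-1},\qquad \phi^-=\wedge^2\phi\otimes\omega^{-1}.\]
If $\pi\simeq\pi^*$ is a discrete series representation with parameter $\phi$, exactly one of $\phi^+$ and $\phi^-$ contains the trivial representation. We call $\phi$ \emph{orthogonal} or \emph{symplectic} accordingly, the similitude $\omega$ being understood, and we set $c(\phi)=1$ or $c(\phi)=-1$.

All local factors are those of parameters, with respect to $\psi$, and $\e(\phi)=\e(1/2,\phi,\psi)$. The parameter of a product is by definition the sum of the parameters. An irreducible $\pi$ embeds in a product of cuspidal representations (of characters, if $F$ is Archimedean). Passing to this product does not change the gamma factors of $\phi_\pi^\pm$, nor those of the tensor products of $\phi_\pi$ with other parameters. By \cite{BH}, or directly if $F$ is Archimedean, an irreducible $\phi$ of dimension $N$ satisfies
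\begin{equation}\label{eq BH}\e(\phi\otimes\phi^\vee)=\det\phi(-1)^{N-1}.\end{equation}

\subsection{Intertwining operators}

Let $M_{\sigma,\sigma'}:\sigma\times\sigma'\to\sigma'\times\sigma$ be the standard intertwining operator, defined with a permutation matrix. Put
\[R_{\sigma,\sigma'}(s)=\gamma(2s,\phi_\sigma\otimes\phi_{\sigma'}^\vee)\,M_{\sigma[s],\sigma'[-s]}.\]
The formula for the Plancherel measure (\cite{Sh1}, and \cite{AP} for inner forms) says that
\begin{equation}\label{eq planch}
M_{\sigma'[-s],\sigma[s]}\,M_{\sigma[s],\sigma'[-s]}\doteq\frac{\gamma(2s+1,\phi_\sigma\otimes\phi_{\sigma'}^\vee)}{\gamma(2s,\phi_\sigma\otimes\phi_{\sigma'}^\vee)}.
\end{equation}
Equivalently $R_{\sigma',\sigma}(-s)R_{\sigma,\sigma'}(s)\doteq\omega_\sigma(-1)^{N'}\omega_{\sigma'}(-1)^N$, where $N$ and $N'$ are the degrees.

\begin{lem}\label{lem R}
Let $\sigma$ and $\sigma'$ be products of discrete series representations with exponents in $(-1/2,1/2)$.
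\begin{enumerate}
\item $R_{\sigma,\sigma'}(s)$ is holomorphic and invertible at $s=0$.
\item If $\sigma,\sigma'$ are unitary discrete series representations, $M_{\sigma[s],\sigma'[-s]}$ has a pole at $0$ exactly when $\sigma\simeq\sigma'$. For $\sigma=\sigma'$ the pole is simple, with scalar residue $\doteq\omega_\sigma(-1)$.
\item $R_{\sigma,\sigma}(0)\doteq\omega_\sigma(-1)^N$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) we may assume that $\sigma,\sigma'$ are discrete series representations. Then $\sigma\times\sigma'$ is irreducible, so the leading terms of $R_{\sigma,\sigma'}$ and $R_{\sigma',\sigma}$ are invertible, and their orders are opposite by \eqref{eq planch}. If the exponents are equal, the orders are equal by adjunction. If $\sigma$ has the larger exponent, both factors of $R_{\sigma,\sigma'}$ are holomorphic and nonzero at $0$. So the orders vanish.

This gives (2), except for the sign of the residue. Take a section with $f_s\left(\begin{smallmatrix}1&\\y&1\end{smallmatrix}\right)=\Phi(y)\,w\otimes w$, where $\Phi\geq0$ has compact support and $\Phi(0)=1$. For $s>0$, the Bruhat decomposition gives
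\[\big(M_{\sigma[s],\sigma[-s]}f_s(1),w\otimes w\big)\doteq\omega_\sigma(-1)\int_{G_W}\Phi(y)\,|(\sigma(y)w,w)|^2\,\nu(y)^{2s}dy,\]
whence the sign. Assertion (3) for discrete series follows from (2) and \eqref{eq BH}. For $\sigma=\sigma_1\times\sigma_2$ it follows by induction from \eqref{eq planch} and
\[R_{\sigma,\sigma}=(1\times R_{\sigma_1,\sigma_2}\times1)(R_{\sigma_1,\sigma_1}\times R_{\sigma_2,\sigma_2})(1\times R_{\sigma_2,\sigma_1}\times1).\qedhere\]
\end{proof}

\subsection{Speh representations}

Let $u(\tau,n)$ be the Langlands quotient of $\tau[\frac{n-1}2]\times\dots\times\tau[\frac{1-n}2]$. For $V$ of degree $2n$, let $\Sigma_V=\Sigma(\tau)$ be its image under Badulescu's map $|\mathrm{LJ}|$. It is zero or an irreducible unitary representation of $\wt G_V$. In odd degree we put $\Sigma_V=0$.

The group $\wt G_V$ has one or two factors $\GL_r(C)$, where $C$ is a division algebra of degree $c\mid d$. We describe $\Sigma_V$ on one factor, following \cite{Ta} and \cite[Section 3]{Ba}. There are an integer $a\mid c$ and a representation $\rho$ in degree $2a$ such that $\Sigma_V\neq0$ exactly when $a\mid n$. In that case $\Sigma_V$ is the unique irreducible subrepresentation of
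\[\rho[\tfrac{a-n}2]\times\rho[\tfrac{3a-n}2]\times\dots\times\rho[\tfrac{n-a}2].\]
The pair $(a,\rho)$ is as follows.
\begin{itemize}
\item If $c=1$, or if $c=2$ and $\tau$ is a discrete series, then $a=1$ and $\JL(\rho)=\tau$.
\item If $\tau$ is cuspidal, then $a=c/\gcd(c,2)$ and $\JL(\rho)=\mathrm{St}_a(\tau)$.
\item Otherwise $\tau$ is a subquotient of a principal series $\chi_1\times\chi_2$. Then $a=c$, and both $\rho$ and $\Sigma_V$ are induced from the character $\chi_1\otimes\chi_2$ of a Levi subgroup with two equal blocks.
\end{itemize}
In particular $\Sigma_V\neq0$ when $\dim V$ is even. In every case the Langlands exponents of $\rho$ are $\pm\theta$ with $0\leq\theta<a/4$.

\begin{prop}\label{prop jacquet}
Let $V=V_1\oplus V_2$, let $P=MU$ be the stabilizer of $V_1$, and let $t\in F^\times$ act by $t$ on $V_1$ and trivially on $V_2$. The unnormalized Jacquet module $(\Sigma_V)_{\wt U}$ is the direct sum of
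\[\delta_{\wt P}^{1/4}\,(\Sigma_{V_1}\otimes\Sigma_{V_2})\]
and of a module whose exponents $\xi$ satisfy $|\xi(t)|<\delta_P(t)^{1/2}$ for $|t|<1$.
\end{prop}

For Archimedean $F$ this refers to the $\wt{\mathfrak u}$-coinvariants of the Harish-Chandra module. Note that $\delta_{\wt P}^{1/4}=\delta_P^{1/2}$ on $P$. We denote by $p=p_{V_1,V_2}$ the projection of $\Sigma_V$ onto the first summand.

\begin{proof}
We work on one factor. List the Langlands exponents of $\Sigma_V$ as $e_1\geq\dots\geq e_{2n}$. Since $\theta<a/4$, the description above gives
\[e_1+\dots+e_j\leq j(2n-j)/4,\]
with equality exactly when $2a\mid j$, and in that case $e_j>e_{j+1}$. We now apply Langlands' lemma (\cite[IV.4, XI.2]{BW}, and \cite{HS} for coinvariants in the Archimedean case). On the normalized Jacquet module of type $(j,2n-j)$, the center of the first block has real exponents at least $-(e_1+\dots+e_j)$. If $e_j>e_{j+1}$, the part where this bound is attained is the irreducible representation obtained by cutting the Langlands data in two.
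\end{proof}

The global counterpart is part of the description of the discrete spectrum by residues of Eisenstein series (\cite{J2}, \cite[Section 5 and the appendix]{Ba}).

\begin{fct}\label{fct global}
Let $\tau$ be cuspidal automorphic, and suppose that $G_V$ splits at infinity. If all the local representations $\Sigma_{V,v}$ are nonzero, their tensor product $\Sigma_V$ occurs once in the discrete spectrum of $\wt G_V$. The constant term along $\wt U$ maps $\Sigma_V$ onto $\delta_{\wt P}^{1/4}(\Sigma_{V_1}\otimes\Sigma_{V_2})$.
\end{fct}

From now on $W'$ denotes a second copy of $W$. When $\wt G_V$ is split, the next result is in \cite{LM} for $p$-adic $F$, and in \cite{CFGK} for all $F$. For inner forms see also \cite{Cai}.

\begin{prop}\label{prop shalika}
\begin{enumerate}
\item Let $V=W\oplus W'$ and $U=\Hom_D(W',W)$. Then $\Hom_{\wt U}(\Sigma_V,\psi_E\circ\trd)$ is a line. A generator $\lambda$ satisfies $\lambda(\diag(g,g)v)=\omega_\tau(g)\lambda(v)$ for $g\in\wt G_W$.
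\item Let $F$ be $p$-adic, and let $R$ be the unipotent radical of the stabilizer of a flag $V'\subset V''\subset V$. Let $\Theta$ be the character of $\wt R$ given, through $\psi_E\circ\trd$, by maps $\xi_1:V'\to V''/V'$ and $\xi_2:V''/V'\to V/V''$ defined over $E$. If $\xi_2\xi_1\neq0$, then $(\Sigma_V)_{\wt R,\Theta}=0$.
\item In the situation of Fact \ref{fct global} with $V=W\oplus W'$, the $(\wt U,\psi_E\circ\trd)$-Fourier coefficient is nonzero on $\Sigma_V$. It is thus a product of local forms $\lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
In (1) and (2) we may assume that $F$ is $p$-adic. By \cite[II.2]{MW}, the germ at $1$ of the character of $u(\tau,n)$ is a combination of those of $\mathbf 1_j\times\mathbf 1_{2n-j}$ for $j\leq n$, with coefficient one for $j=n$. Up to sign, these representations transfer to representations of the same kind or to zero. So only nilpotent orbits of square zero occur in the germ of $\Sigma_V$. In case (1), the largest of them has, up to sign, the same coefficient as for the representation induced from the trivial character of $\wt P$, which has a unique $(\wt U,\psi_E\circ\trd)$-functional. By \cite{MW} and \cite{Va}, this proves (2) and the first assertion of (1).

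Suppose that (3) fails. Then the Fourier coefficients along $\wt U$ indexed by invertible elements all vanish. Hence $\Sigma_V$ is killed by every test function on $\wt U$, at a finite place, whose Fourier transform is supported on invertible elements. This contradicts the existence of $\lambda$ at that place.

It remains to identify the character by which $\wt G_W$ acts on $\lambda$, and we work on one factor. For a principal series $\tau$, the form $\lambda$ is a Jacquet integral and the character is $\omega_\tau$. A unitary discrete series is automorphic, so we may use (3). The product of the local characters is then trivial on rational points, and it equals $\omega_\tau$ at almost all places. By weak approximation it equals $\omega_\tau$ everywhere.
\end{proof}

\subsection{Root numbers}

Let $\pi\simeq\pi^*$ be a discrete series representation in degree $2n$, with parameter $\phi$. The character $\alpha=\omega_\pi\omega^{-n}$ is quadratic, and it is trivial when $\phi$ is symplectic. We define the sign
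\[\e(\pi,\tau)=\alpha(\kappa)\,\eta(-1)^n\,\e(\phi\otimes\As(\tau)).\]

\begin{lem}\label{lem root}
One has $\e(\phi^-)/\e(\phi^+)=\omega(-1)^n$. If $F$ is $p$-adic and $\phi$ is orthogonal, then $\e(\pi,\tau)=1$.
\end{lem}
\begin{proof}
By \eqref{eq BH}, $\e(\phi^+)\e(\phi^-)=\omega_\pi(-1)$. On the other hand $\e(\phi^-)^2=\det\phi^-(-1)=\omega_\pi(-1)\omega(-1)^n$. This gives the first assertion.

If $\phi$ is orthogonal, $\phi\otimes\As(\tau)$ takes values in the subgroup $\Gamma=(\mathrm O_{2n}\times\mathrm O_4)/\{\pm1\}$ of $\mathrm{SO}_{8n}(\BC)$. By Deligne's theorem (\cite{De}, \cite[Section 5]{GGP}), its root number is $1$ exactly when it lifts to $\mathrm{Spin}_{8n}(\BC)$. The weights are $\pm e_i\pm f_j$. Half the sum of the $e_i\pm f_j$ is $2\sum e_i$, which is a character of the maximal torus of $\Gamma^\circ$. So $\Gamma^\circ$ lifts, necessarily uniquely, and the spin cover of $\Gamma$ is inflated from $\Gamma/\Gamma^\circ$. The root number therefore depends only on $\alpha$ and $\eta$. We compute it on $(\alpha\oplus\mathbf 1^{\oplus(2n-1)})\otimes(\eta\oplus\mathbf 1^{\oplus3})$. Since $\e(\alpha\eta)=\alpha(\kappa)\e(\alpha)\e(\eta)$, we get $\alpha(\kappa)\eta(-1)^n$.
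\end{proof}

\section{Zeta integrals and parabolic induction}\label{sec zeta}

\subsection{The integrals}

Let $\pi$ be a representation of finite length of $G_W$. Let $V=W\oplus W'$, let $P=MU$ be the stabilizer of $W$, and let $G_W^\Delta\subset M$ be the diagonal. We write $a$ for $\diag(a,1)$ when $a\in G_W$, and $\langle\ \rangle$ for the natural linear form on $\pi\otimes\pi^*$. For $f_s\in\pi[s]\times\pi^*[-s]$, $w\in\pi\otimes\pi^*$ and $v\in\Sigma_V$, put
\begin{align*}
Z_\pi(s,f_s\otimes v)&=\int_{G_W^\Delta U\backslash G_V}\langle f_s(g)\rangle\,\lambda(gv)\,dg,\\
z_\pi(s,w\otimes v)&=\int_{G_W}\langle(\pi(a)\otimes1)w\rangle\,\lambda(av)\,\nu(a)^{s-N/2}da.
\end{align*}
For $x\in\wt U$ we have
\begin{equation}\label{eq kir}\lambda(axv)=\psi_E(\trd(ax))\,\lambda(av).\end{equation}
So $\lambda(av)$ vanishes, or decays rapidly, when $a$ is large in $\mathrm{End}_D(W)$. It also has moderate growth (see the proof of Proposition \ref{prop poles}). Both integrals therefore converge for $\Re s$ large.

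The form $Z_\pi(s)$ is $G_V$-invariant and corresponds to $z_\pi(s)$ under Frobenius reciprocity:
\[Z_\pi(s,f_s\otimes v)=\int_{P\backslash G_V}z_\pi(s,f_s(g)\otimes gv)\,dg.\]
Conversely, each value of $z_\pi$ is a finite sum of values of $Z_\pi$ on sections supported in the open Bruhat cell. For Archimedean $F$ this uses the Dixmier-Malliavin lemma. The two families thus have the same order at every point where they are meromorphic.

By \eqref{eq kir}, convolving $v$ with a Schwartz function on $\wt U$ multiplies $\lambda(av)$ by its Fourier transform. Take this transform supported near $1$. We obtain, for each $s_0$, vectors $w$ and $v$ such that
\begin{equation}\label{eq nonzero}z_\pi(s,w\otimes v)\text{ is entire and nonzero at }s_0,\end{equation}
and such that $v$ has zero image in $(\Sigma_V)_{\wt U}$ when $F$ is $p$-adic. Finally, if $\pi$ has a central character and $t\in F^\times\subset G_W$, then
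\begin{equation}\label{eq center}z_\pi(s,w\otimes tv)=\omega_\pi(t)^{-1}|t|^{N(N/2-s)}\,z_\pi(s,w\otimes v).\end{equation}

Proposition \ref{prop jacquet} provides a substitute for closed intertwining periods. Let $V=V_1\oplus V_2$, and let $\ell_i$ be a $G_{V_i}$-invariant form on $\sigma_i\otimes\Sigma_{V_i}$. Then
\[\Lambda(\ell_1\otimes\ell_2)(f\otimes v)=\int_{P\backslash G_V}(\ell_1\otimes\ell_2)\big(f(g)\otimes p(gv)\big)\,dg\]
is an invariant form on $(\sigma_1\times\sigma_2)\otimes\Sigma_V$. As above, the order of a meromorphic family $\Lambda(\ell_1(s)\otimes\ell_2(s))$ is the sum of the orders of $\ell_1(s)$ and $\ell_2(s)$.

\subsection{Two identities}

Suppose that $W\oplus V_0\oplus W'$ is a direct summand of $V$. Put
\[X=\Hom_D(V_0,W),\qquad Y=\Hom_D(W',V_0),\qquad C=\Hom_D(W',W),\]
and let $X^-$ and $Y^-$ be the groups opposite to $X$ and $Y$.

\begin{lem}\label{lem exchange}
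Let $\mu$ be a nonzero linear form on $\Sigma_V$ (or a nonzero linear map, if $F$ is $p$-adic) which is $\wt X$-invariant and $(\wt C,\psi_E\circ\trd)$-equivariant. Then $\mu^\sharp(v)=\int_{\wt Y}\mu(yv)dy$ converges, $\mu^\sharp\neq0$, and
\[\int_X\mu^\sharp(xv)\,dx\doteq\int_Y\mu(yv)\,dy.\]
\end{lem}
\begin{proof}
We have $\mu(yxv)=\psi_E(-\trd(xy))\mu(yv)$. Hence $y\mapsto\mu(yv)$ is a Schwartz function on $\wt Y$, with Fourier transform $x\mapsto\mu^\sharp(xv)$. The orthogonal of $X$ in $\wt Y$ is $Y$.
\end{proof}

\begin{prop}\label{prop mult}
Let $\pi=\pi_1\times\pi_2$. For a normalization of $\lambda$ independent of $\pi_1$ and $\pi_2$, and for $\Re s$ large,
\[Z_\pi(s)\doteq\Lambda\big(Z_{\pi_1}(s)\otimes Z_{\pi_2}(s)\big)\circ\big(1\times M_{\pi_2[s],\pi_1^*[-s]}\times1\big).\]
\end{prop}
\begin{proof}
Write $W=W_1\oplus W_2$ and $V_i=W_i\oplus W_i'$. Apply Lemma \ref{lem exchange} to $W_1\oplus W_2\oplus W_1'$ and to $\mu=(\lambda_1\otimes\lambda_2)\circ p_{V_1,V_2}$. The form $\mu^\sharp$ is $(\wt U,\psi_E\circ\trd)$-equivariant, so we may take $\lambda=\mu^\sharp$.

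Let $R$ and $R^+$ be the unipotent radicals for the orderings $(W_1,W_2,W_1',W_2')$ and $(W_1,W_1',W_2,W_2')$. Let $L=G_{W_1}^\Delta\times G_{W_2}^\Delta$. View $f_s$ in $\pi_1[s]\times\pi_2[s]\times\pi_1^*[-s]\times\pi_2^*[-s]$, and let $\langle\ \rangle'$ be the product of the pairings for $\pi_1$ and $\pi_2$. Consider
\begin{equation}\label{eq I}\int_{L(R\cap R^+)\backslash G_V}\langle f_s(g)\rangle'\,\mu(gv)\,dg.\end{equation}
The integrand transforms under $L$ by $\delta_R^{1/2}\delta_{R^+}^{1/2}=\delta_{R\cap R^+}$, as required. Use the coordinates $g=ayk$, with $a\in G_{W_1}\times G_{W_2}$, $y\in Y^-$ and $k$ in a maximal compact subgroup. Then $\mu(gv)=\mu(akv)$. By moderate growth of matrix coefficients, there are $b,b'>0$ with
\[|\langle f_s(g)\rangle'|\ll\|a\|^b\,\nu(a)^{\Re s}\,\|y\|^{b-b'\Re s}.\]
So \eqref{eq I} converges absolutely for $\Re s$ large.

Integrating first over $Y^-=(R\cap R^+)\backslash R^+$ gives the right hand side of the statement. Here the intertwining integral commutes with $\langle\ \rangle'$. Indeed, for $\Re s$ large, its truncations converge in a finite dimensional space if $F$ is $p$-adic, and for any given seminorm if $F$ is Archimedean.

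Now integrate first over $Y=(R\cap R^+)\backslash R$. By Lemma \ref{lem exchange} we get a positive multiple of
\[\int_{LR\backslash G_V}\langle f_s(g)\rangle'\int_X\lambda(xgv)\,dx\,dg=\int_{Q^\Delta U\backslash G_V}\langle f_s(g)\rangle'\,\lambda(gv)\,dg,\]
where $Q\subset G_W$ is the stabilizer of $W_1$. This last integral also converges absolutely for $\Re s$ large. Integration over $Q\backslash G_W$ turns $\langle\ \rangle'$ into $\langle\ \rangle$, so it equals $Z_\pi(s,f_s\otimes v)$.
\end{proof}

\begin{prop}\label{prop three}
Let $F$ be $p$-adic and $V=W\oplus V_0\oplus W'$. Let $\sigma$ and $\pi$ be irreducible representations of $G_W$ and $G_{V_0}$, and let $\ell$ be a nonzero invariant form on $\pi\otimes\Sigma_{V_0}$. There is a constant $c\neq0$ such that, for $\Re s$ large,
\[\Lambda\big(Z_\sigma(s)\otimes\ell\big)\circ\big(1\times M_{\pi,\sigma^*[-s]}\big)=c\,\Lambda\big(\ell\otimes Z_\sigma(s)\big)\circ\big(M_{\sigma[s],\pi}\times1\big)\]
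on $(\sigma[s]\times\pi\times\sigma^*[-s])\otimes\Sigma_V$.
\end{prop}
\begin{proof}
Put $V_1=W\oplus W'$, and let $N$ be the degree of $W$. Consider the two maps
\[\mu_+=(\lambda\otimes1)\circ p_{V_1,V_0},\qquad\mu_-=(1\otimes\lambda)\circ p_{V_0,V_1}\]
from $\Sigma_V$ to $\Sigma_{V_0}$. We claim that $\mu_+^\sharp$ is a multiple of $\mu_-$.

The map $\mu_+^\sharp$ factors through the twisted coinvariants of $\Sigma_V$ under $\wt Y\wt C$. The group $\wt X^-$ acts on this space. By Proposition \ref{prop shalika} (2), none of its non trivial characters occurs as a quotient, so it acts trivially. Thus $\mu_+^\sharp$ factors through the Jacquet module for the stabilizer of $V_0$. Next, $\mu_+$ is $\wt G_{V_0}$-equivariant with values in $\Sigma_{V_0}[-N/2]$. A change of variable in $\wt Y$ shows that $\mu_+^\sharp$ is equivariant with values in $\Sigma_{V_0}[N/2]$, as is $\mu_-$. By Proposition \ref{prop jacquet} it factors through $p_{V_0,V_1}$. The claim follows from Schur's lemma and Proposition \ref{prop shalika} (1).

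Let $R$, $R^+$, $R^-$ be the unipotent radicals for the orderings $(W,V_0,W')$, $(W,W',V_0)$, $(V_0,W,W')$. Let $L=G_W^\Delta\times G_{V_0}$, and put
\[I_\pm=\int_{L(R\cap R^\pm)\backslash G_V}(\langle\ \rangle\otimes\ell)\big(f_s(g)\otimes\mu_\pm(gv)\big)\,dg.\]
In the coordinates used for \eqref{eq I}, the vectors $\mu_\pm(akv)$ stay in a finite dimensional space. Moreover $\ell(\,\cdot\otimes v_0)$ is a smooth linear form on $\pi$ for each $v_0\in\Sigma_{V_0}$. So $I_\pm$ converge absolutely for $\Re s$ large, by the same estimate.

Integrating first over $Y^-$ in $I_+$ and over $X^-$ in $I_-$ gives the two sides of the statement. Integrating first over $Y$ in $I_+$ and over $X$ in $I_-$ gives two integrals over $LR\backslash G_V$. They agree up to a nonzero constant, by Lemma \ref{lem exchange} and the claim.
\end{proof}

\section{The functional equation}\label{sec fe}

Let $\pi$ be a representation of $G_W$ which is a product of irreducible representations, and let $\phi$ be its parameter. Put
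\begin{align*}
\CL(s,\pi)&=\frac{L(s+\frac12,\phi\otimes\As(\tau))\,L(2s,\phi^-)}{L(2s+1,\phi^+)},\\
\Gamma(s,\pi)&=(-1)^{N-m}\omega_\pi(-\kappa)|\kappa|^{Ns}\Big(\frac{\omega_\tau(\iota)}{\e(\eta)}\Big)^{N}\,\frac{\gamma(s+\frac12,\phi\otimes\As(\tau))\,\gamma(2s+1,\phi^-)}{\gamma(2s,\phi^+)}.
\end{align*}
Up to an exponential factor, $\Gamma(s,\pi)$ is equal to
\begin{equation}\label{eq GammaL}\frac{\CL(-s,\pi^*)}{\CL(s,\pi)}\cdot\frac{L(2s,\phi^+\oplus\phi^-)}{L(2s+1,\phi^+\oplus\phi^-)}.\end{equation}

\begin{thm}\label{thm fe}
The family $Z_\pi(s)$ extends meromorphically to $\BC$, and
\[Z_{\pi^*}(-s)\circ M_{\pi[s],\pi^*[-s]}\doteq\Gamma(s,\pi)\,Z_\pi(s).\]
\end{thm}

The proof occupies this section. Replacing $\psi$ by $\psi(t\,\cdot)$, or $\iota$ by $t\iota$, multiplies $\Gamma(s,\pi)$ by $\omega_\pi(t)^2\omega(t)^{-N}|t|^{2Ns}$ up to a positive constant. By \eqref{eq center} it has the same effect on the ratio of the two integrals. So $\psi$ and $\iota$ may be chosen freely.

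\subsection{Reduction to cuspidal representations}\label{sec red}

Suppose that the theorem holds for $\pi_1$ and $\pi_2$, and let $\pi=\pi_1\times\pi_2$. Omitting $s$, we have
\[M_{\pi,\pi^*}=(1\times M_{\pi_1,\pi_2^*}\times1)(M_{\pi_1,\pi_1^*}\times M_{\pi_2,\pi_2^*})(1\times M_{\pi_2,\pi_1^*}\times1).\]
Apply Proposition \ref{prop mult} to $\pi$ and to $\pi^*$. This gives the continuation of $Z_\pi$, and a functional equation with factor $\Gamma(s,\pi_1)\Gamma(s,\pi_2)M_{\pi_2^*,\pi_1}M_{\pi_1,\pi_2^*}$. By \eqref{eq planch} this factor is $\doteq\Gamma(s,\pi)$.

The continuation and the functional equation also pass from $\pi$ to a subrepresentation $\pi_0$. Indeed, on $\pi_0[s]\times\pi^*[-s]$ the restriction of $Z_\pi$ is the pull back of $Z_{\pi_0}$. The same holds on the dual side, and intertwining operators are functorial. It is therefore enough to treat unitary cuspidal representations, and characters when $F$ is Archimedean.

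\subsection{Characters}\label{sec char}

Let $N=1$ and $\pi=\chi$, so that $\Sigma_V=\tau$. Put $\chi_s=\chi[s]$. Up to a nonzero entire factor, every flat section is of the form
\[f_s(g)=\chi_s(\det g)|\det g|^{1/2}\int_{F^\times}\Phi((0,t)g)\,\chi_s^2\omega^{-1}(t)\,|t|\,d^\times t.\]
Extend $\chi_s$ to $E^\times$, and let $B(g)=\chi_s(\det g)\lambda(gv)$. Then $Z_\chi(s,f_s\otimes v)$ is the Rankin-Selberg or Asai integral
\[\Psi(B,\Phi)=\int_{U\backslash\GL_2(F)}B(g)\,\Phi((0,1)g)\,|\det g|^{1/2}dg.\]
Put $B^\vee(g)=B\big(\left(\begin{smallmatrix}&1\\1&\end{smallmatrix}\right){}^tg^{-1}\big)$. Tate's functional equation gives
\[Z_{\chi^*}(-s,Mf_s\otimes v)\doteq\chi(-1)\,\gamma(2s,\chi^2\omega^{-1})^{-1}\,\Psi(B^\vee,\widehat\Phi).\]
By \cite{J1} when $E$ is split and by \cite{BP} when it is a field, these integrals are meromorphic and
\[\Psi(B^\vee,\widehat\Phi)=\chi_s(\kappa)\,\omega_\tau(\iota)\,\e(\eta)^{-1}\,\gamma(s+\tfrac12,\chi\otimes\As(\tau))\,\Psi(B,\Phi).\]
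This proves the theorem for $N=1$. By Section \ref{sec red}, it holds whenever $D=F$ and $\pi$ embeds in a principal series. In particular it holds for Archimedean $F$.

When $D=F$ and all data are unramified, the normalized spherical vectors satisfy
\begin{equation}\label{eq unr}Z_\pi(s,f_s^0\otimes v^0)=\CL(s,\pi).\end{equation}
This is classical for $N=1$. The general case follows from the Gindikin-Karpelevich formula and Proposition \ref{prop mult}. Indeed, in the proof of that proposition all constants are then $1$, and $\mu(yv^0)$ is supported on integral $y$, so that $\mu^\sharp(v^0)=\mu(v^0)$.

We also need one computation over a division algebra.

\begin{lem}\label{lem div}
Let $F$ be $p$-adic, $m=1$, $E=F\times F$ and $\iota=(1,-1)$. Suppose that $\psi$, $\tau$ and the character $\pi=\chi$ are unramified. Then the identity of Theorem \ref{thm fe} holds on vectors fixed by $\GL_2(O_D)$, and both sides are nonzero.
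\end{lem}
\begin{proof}
Let $q$ be the residual cardinality of $F$ and $\varpi$ a uniformizer. Put $u=\chi(\varpi)q^{-s}$ and $x=u^2\omega(\varpi)^{-1}$. Each factor of $\Sigma_V$ is an unramified principal series of $\GL_2(D)$, say with parameters $\alpha,\beta$. The dual of $O_D$ is $\varpi_D^{1-d}O_D$. As for $\GL_2(F)$, the spherical Jacquet integral at $\varpi_D^{j+1-d}$ vanishes for $j<0$, and is proportional to $q^{-dj/2}(\alpha^{j+1}-\beta^{j+1})/(\alpha-\beta)$ for $j\geq0$. Summing over $j$, and normalizing $\lambda$ suitably, we find
\[Z_\chi(s,f_s^0\otimes v^0)=u^{1-d}(1-xq^{-d})\,L(s+\tfrac12,\phi\otimes\As(\tau)),\qquad Mf_s^0\doteq\frac{1-xq^{-d}}{1-x}f^0_{-s},\]
where $\phi=\chi\otimes S_d$. On the dual side $u$ becomes $u/x$. The ratio of the two integrals is therefore a positive multiple of
\[x^{d-1}\,\frac{1-x^{-1}q^{-d}}{1-x}\,\frac{L(\frac12-s,(\phi\otimes\As(\tau))^\vee)}{L(\frac12+s,\phi\otimes\As(\tau))}.\]
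This is $\doteq\Gamma(s,\chi)$, because $\e(s+\frac12,\phi\otimes\As(\tau))=x^{2(d-1)}$ and
\[\frac{\gamma(2s+1,\phi^-)}{\gamma(2s,\phi^+)}=\prod_{j=0}^{d-1}\gamma(2s-j,\chi^2\omega^{-1})^{-1}\doteq(-x)^{1-d}\,\frac{1-x^{-1}q^{-d}}{1-x}.\qedhere\]
\end{proof}

\subsection{Cuspidal representations}\label{sec cusp}

Let $F$ be $p$-adic, $N>1$, and $\pi$ unitary cuspidal.

Suppose first that $\tau$ is automorphic. Thus $F=k_{v_0}$, and we use the letters $E,\iota,\tau,\psi$ for the global objects. Let $j/N$, with $1\leq j\leq N$, be the Hasse invariant of $D$. Choose a set $S_0$ of $j$ other finite places, split in $E$ and unramified for all the data. Let $\CA$ be the algebra of degree $N$ with invariants $j/N$ at $v_0$, $-1/N$ on $S_0$, and $0$ elsewhere. Then $\CA$ and the simple factors of $\CA\otimes E$ are division algebras. We take $W=\CA$ and $V=W\oplus W'$. At the places of $S_0$ we have $\Sigma_W=0$, so the automorphic representation $\Sigma_V$ is cuspidal by Fact \ref{fct global}.

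We next globalize $\pi$ by the usual Poincar\'e series. Extend $\omega_\pi$ to a unitary Hecke character unramified at the other finite places. Consider a product of local functions with this central character: a matrix coefficient of $\pi$ at $v_0$, the unit of the spherical Hecke algebra at the other finite places, and a function with small support modulo the center at infinity, all equal to $1$ at the identity. Its sum over $k^\times\backslash\CA^\times$ is nonzero at the identity. Hence there is an automorphic representation $\Pi$ of $G_W(\BA)$ with $\Pi_{v_0}=\pi$ which is spherical at all other finite places. On $S_0$ it is an unramified character.

Let $\CE(s,f)$ be the Eisenstein series attached to $f_s\in\Pi[s]\times\Pi^*[-s]$, and let $\varphi\in\Sigma_V$. The constant term of $\varphi$ along $U$ is $\sum_{\xi\in\CA^\times}\lambda(\xi g\varphi)$, where $\lambda$ is the global Fourier coefficient. So for $\Re s$ large and factorizable data, unfolding gives
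\begin{equation}\label{eq unfold}
\int_{\BA^\times G_V(k)\backslash G_V(\BA)}\CE(s,f)\,\varphi=\int_{(G_W^\Delta U)(\BA)\backslash G_V(\BA)}\langle f_s(g)\rangle\,\lambda(g\varphi)\,dg=\prod_vZ_{\Pi_v}(s,f_{s,v}\otimes\varphi_v).
\end{equation}
Here $\langle\varphi_1\otimes\varphi_2\rangle$ is the integral of $\varphi_1\varphi_2\omega^{-1}$ over $\BA^\times G_W(k)\backslash G_W(\BA)$.

The partial $L$-functions occurring in $\CL^S(s,\Pi)$ are meromorphic, and satisfy functional equations whose local factors are the gamma factors of the parameters. For $\Pi\times\As(\tau)$ this follows from Rankin-Selberg theory, since $\As(\tau)$ is automorphic on $\GL_4$ (\cite{Ra}, \cite{Kr}). For the twisted exterior and symmetric squares it follows from \cite{Sh1} and \cite{She}. If $\JL(\Pi)$ is not cuspidal, we apply these results to its cuspidal support. This does not change the local gamma factors, as $\mathrm{LJ}$ is compatible with cuspidal supports.

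Now \eqref{eq unfold}, \eqref{eq unr} and \eqref{eq nonzero} give the continuation of $Z_\pi$. Combine them with $\CE(s,f)=\CE(-s,M(s)f)$, the Gindikin-Karpelevich formula and \eqref{eq GammaL}. For a large finite set $S$ of places, we obtain
\[\bigotimes_{v\in S}Z_{\Pi_v^*}(-s)\circ M_{\Pi_v[s],\Pi_v^*[-s]}\doteq\prod_{v\in S}\Gamma(s,\Pi_v)\bigotimes_{v\in S}Z_{\Pi_v}(s).\]
We have used that the elementary factors in $\Gamma(s,\Pi_v)$ have product $1$. For the signs this is the congruence $N-m\equiv j(N-1)\bmod2$, which holds because $m=\gcd(j,N)$. At each $v\in S-\{v_0\}$ the local identity is known, by Section \ref{sec char}, on some vectors for which it is nonzero. It follows at $v_0$.

It remains to treat tempered $\tau$. Unitary discrete series are automorphic. In a family $\chi_1[z]\times\chi_2[-z]$ of unitary principal series, with $z\in i\BR$, the automorphic members are dense. To see this, use automorphic induction from a quadratic extension split at the given place, and the density of local components of unitary Hecke characters.

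In such a family, $\lambda$ is a Jacquet integral, polynomial in $q^{\pm z}$ and nowhere zero. The coefficients of $\pi$ have compact support modulo the center. So on flat sections $z_\pi$ is a Laurent series in $q^{-s}$ with coefficients polynomial in $q^{\pm z}$. By the geometric lemma, some monic polynomial $Q_z$ with such coefficients annihilates the action of $\varpi$ on $(\Sigma_V)_{\wt U}$. By \eqref{eq kir}, the series for $Q_z(\varpi)v$ is finite for each $z$. By Baire's theorem it is then finite uniformly in $z$. Hence, by \eqref{eq center}, the integrals are rational in $(q^{-s},q^z)$, with a denominator which vanishes identically for no value of $z$. Neither side of the functional equation vanishes identically at any $z$, by \eqref{eq nonzero}. The equation therefore passes to the limit. This completes the proof of Theorem \ref{thm fe}.\qed

\section{Trilinear periods of discrete series representations}\label{sec disc}

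In this section $\pi$ is a unitary discrete series representation of $G_W$ with parameter $\phi$. We call it \emph{distinguished} if $\Hom_{G_W}(\pi\otimes\Sigma_W,\BC)\neq0$. Let $o(\pi)$ be the order of the pole of $Z_\pi(s)$ at $s=0$. It is non negative by \eqref{eq nonzero}.

\subsection{Poles and distinction}

\begin{prop}\label{prop poles}
The family $Z_\pi(s)$ is holomorphic for $\Re s>0$, and $o(\pi)\leq1$. If $o(\pi)=1$, the residue of $z_\pi$ factors through $p_{W,W'}$. In that case $N$ is even, $\omega_\pi=\omega^{N/2}$, and $\pi$ is distinguished when $F$ is $p$-adic.
\end{prop}
\begin{proof}
Write $a=k_1tk_2$, with $k_1,k_2$ in a fixed compact set and $t=\diag(t_1,\dots,t_m)$, where $t_i\in F^\times$ and $|t_1|\leq\dots\leq|t_m|$. Let $\delta_0$ be the modulus of the upper triangular minimal parabolic subgroup of $G_W$. We claim that, for some $b$ and all $b'$,
\begin{equation}\label{eq bound}|\lambda(av)|\ll\delta_0(t)^{1/2}\nu(t)^{N/2}(1+\log\|t\|)^b(1+|t_m|)^{-b'}.\end{equation}
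By the equivariance of $\lambda$ and \eqref{eq kir}, we may assume that $a=t$ and $|t_m|\leq1$. Then $t$ lies in the closed negative chamber of $\wt G_V$. Let $w_0$ be the long Weyl element of $\wt G_W$. The form $\lambda'=\lambda\circ\diag(1,w_0)$ is equivariant under a subgroup whose product with the lower triangular minimal parabolic subgroup of $\wt G_V$ is open. If $F$ is $p$-adic, $\lambda'(tv)$ is therefore unchanged when $\lambda'$ is averaged over a small open subgroup independent of $t$, so it is a matrix coefficient. If $F$ is Archimedean, $\lambda'$ is tame in the sense of \cite[15.2]{Wa}. In both cases $\lambda'(tv)$ is bounded by the exponents of the Jacquet modules, up to a power of $\log\|t\|$. Proposition \ref{prop jacquet} and its proof give \eqref{eq bound}.

The coefficients of $\pi$ are $\ll\delta_0(t)^{1/2}|t_1/t_m|^\varepsilon$ for some $\varepsilon>0$, and the Haar measure is $\ll\delta_0(t)^{-1}dt$. Thus $z_\pi(s)$ converges for $\Re s>0$. If $v$ has zero image in $(\Sigma_V)_{\wt U}$, then by \eqref{eq kir} we gain a factor $|t_m|$ in \eqref{eq bound}. The integral then converges in a neighbourhood of $s=0$.

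Let $T$ be the action on $\Sigma_V$ of $\varpi\in F^\times\subset G_W$. If $F$ is Archimedean, let $T$ instead be the infinitesimal generator of $\BR_{>0}$, and consider only $K$-finite vectors, which suffices by density. By \eqref{eq center}, $z_\pi(s,w\otimes Tv)=x(s)z_\pi(s,w\otimes v)$ for a function $x$ with $x'(0)\neq0$. The value $x(0)$ corresponds to a character of absolute value $\delta_P^{1/2}$. So there is a polynomial $Q$ with $Q(x(0))\neq0$ such that $Q(T)$ kills the second summand in Proposition \ref{prop jacquet}.

For $v\in\ker p$, the vector $Q(T)v$ has zero image in the Jacquet module. Hence $z_\pi(s,w\otimes v)$ is holomorphic at $0$. On the image of $p$ the operator $T$ is a scalar $x_0$. So for any $v$, the function $(x(s)-x_0)z_\pi(s,w\otimes v)$ is holomorphic at $0$. The pole is therefore at most simple. Its residue is a $G_W\times G_W$-invariant form on $(\pi\otimes\Sigma_W)\otimes(\pi^*\otimes\Sigma_W)$, which gives the last assertions.
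\end{proof}

\begin{prop}\label{prop converse}
Let $F$ be $p$-adic and $\pi$ distinguished. Then $\pi\simeq\pi^*$, $o(\pi)=1$, and the space $\Hom_{G_W}(\pi\otimes\Sigma_W,\BC)$ is a line.
\end{prop}
\begin{proof}
Take $\ell\neq0$ in this space, and apply Proposition \ref{prop three} with $\sigma=\pi$. The two families $\Lambda$ there have a pole of order exactly $o(\pi)$ at $0$. By Lemma \ref{lem R}, $M_{\pi[s],\pi}$ has a simple pole with nonzero scalar residue. So $M_{\pi,\pi^*[-s]}$ must have a pole as well, which means that $\pi\simeq\pi^*$.

Identify $\pi^*$ with $\pi$, and write $V=W_1\oplus W_2\oplus W_3$. Let $z_0$ be the leading coefficient of $z_\pi$ at $0$. Compare leading terms in Proposition \ref{prop three} and apply Frobenius reciprocity. We obtain, on $\pi^{\otimes3}\otimes\Sigma_V$,
\begin{equation}\label{eq lead}(z_0\otimes\ell)\circ p_{W_1\oplus W_2,W_3}=c'\,(\ell\otimes z_0)\circ p_{W_1,W_2\oplus W_3},\qquad c'\neq0.\end{equation}
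The right hand side is invariant under the action on $\Sigma_V$ of $\wt U$, where $U=\Hom_D(W_2,W_1)$. Hence $z_0$ is $\wt U$-invariant. If $o(\pi)$ were $0$, this would contradict \eqref{eq nonzero}. So $o(\pi)=1$.

By Proposition \ref{prop poles}, $z_0=B\circ p$ for a nonzero bilinear form $B$ on $\pi\otimes\Sigma_W$, which does not depend on $\ell$. The two iterated projections $\Sigma_V\to\Sigma_W^{\otimes3}$ are proportional, by Proposition \ref{prop jacquet} applied twice. So \eqref{eq lead} says that $B\otimes\ell$ and $\ell\otimes B$ are proportional. This forces $B$ to be a multiple of $\ell\otimes\ell$. Thus $\ell$ is unique up to scaling.
\end{proof}

\subsection{The parity of the pole}

Suppose that $N=2n$ and $\pi\simeq\pi^*$. Let $\beta$ be a nonzero bilinear form on $\pi$ with $\beta(gw,gw')=\omega(g)\beta(w,w')$. Define the sign $b(\pi)$ by
\[\beta(w',w)=b(\pi)\,\omega(-1)^n\,\beta(w,w').\]
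It depends only on $\pi$ and $\omega$.

\begin{prop}\label{prop parity}
One has $(-1)^{o(\pi)}=(-1)^m\,b(\pi)\,c(\phi)\,\e(\pi,\tau)$.
\end{prop}
\begin{proof}
Use $\beta$ to identify $\pi^*$ with $\pi$. Then $Z_{\pi^*}=b(\pi)\omega(-1)^nZ_\pi$. By Theorem \ref{thm fe} and Lemma \ref{lem R} (2), the function $\Gamma(s,\pi)$ has a simple pole at $0$, with residue
\[\doteq(-1)^{o(\pi)}\,b(\pi)\,\omega(-1)^n\,\omega_\pi(-1).\]
We compute the same residue from the definition. The parameter $\phi\otimes\As(\tau)$ is selfdual and its $L$-factor is finite at $1/2$, so its gamma factor at $1/2$ is its root number. The functions $L(s,\phi^\pm)$ are positive for $s>0$. Exactly one of them has a pole at $0$, and it is simple. The quotient $\gamma(2s+1,\phi^-)/\gamma(2s,\phi^+)$ involves $L(-2s,\phi^-)L(2s,\phi^+)$, so its residue is $\doteq c(\phi)\e(\phi^-)/\e(\phi^+)$. By Lemma \ref{lem root} this is $c(\phi)\omega(-1)^n$. Finally $(\omega_\tau(\iota)/\e(\eta))^N=\omega(\kappa)^{-n}\eta(-1)^n$. The residue of $\Gamma(s,\pi)$ is thus
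\[\doteq(-1)^m\,\omega_\pi(-1)\,\e(\pi,\tau)\,c(\phi)\,\omega(-1)^n.\qedhere\]
\end{proof}

For $\omega=1$ the next result is a theorem of Prasad and Ramakrishnan \cite{PR}.

\begin{prop}\label{prop sign}
One has $b(\pi)=(-c(\phi))^m$.
\end{prop}
\begin{proof}
We start with an argument of Prasad \cite{P3}. Let $\Theta$ be a unitary character of a subgroup $S$ such that $\Hom_S(\pi,\Theta)$ is a line. Let $u$ be an involution normalizing $S$, with $\Theta(ugu)=\omega(g)\Theta(g)^{-1}$ for $g\in S$ and $\omega(u)=\omega(-1)^n$. We claim that $b(\pi)=1$. Write $\beta(w,w')=(w,Jw')$ with $J$ antilinear. Then $Jg=\omega(g)^{-1}gJ$ and $J^2\doteq b(\pi)\omega(-1)^n$, so $(Ju)^2\doteq b(\pi)$. Now $\ell\mapsto\overline{\ell\circ Ju}$ is an antilinear automorphism of the line $\Hom_S(\pi,\Theta)$. Its square is positive, which proves the claim.

When $D=F$ the claim applies to the Whittaker model, with $u=\diag(1,-1,\dots,1,-1)$. So we may assume that $F$ is $p$-adic. When $m$ is even, the claim also applies, with $u=\diag(I_{m/2},-I_{m/2})$, as soon as $\pi$ has a Shalika functional for the character $\omega(g)\psi(\trd x)$. Indeed, by \cite[Theorem 1.2]{BPW} the space of such functionals has the same dimension for $\pi$ and for $\JL(\pi)$, and this dimension is at most one by \cite{CS}.

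We now apply Proposition \ref{prop parity} with $E=F\times F$, $\tau_1=\chi_1\times\chi_2$ and $\tau_2=\chi_3\times\chi_4$, where the $\chi_i$ are unitary with product $\omega^{-1}$. The parameter $\phi\otimes\As(\tau)$ is the sum of $\phi\chi_1\chi_3\oplus\phi\chi_1\chi_4$ and of its dual, so $\e(\pi,\tau)=1$. Thus
\begin{equation}\label{eq aux}(-1)^{o(\pi)}=(-1)^m\,b(\pi)\,c(\phi).\end{equation}
If $m$ is odd, then $\Sigma_W=0$, so $o(\pi)=0$ and we are done.

Let $m$ be even, and take $\chi_1\chi_3$ and $\chi_1\chi_4$ in general position. We show that $o(\pi)=1$ implies that $\pi$ has a Shalika functional. The representation $\pi$ is then distinguished, and $\Sigma_W$ is a space of sections over the pairs $(W_1,W_2)$ of subspaces of dimension $m/2$. If $W_1\cap W_2\neq0$, the stabilizer of the pair contains the unipotent radical attached to the flag $W_1\cap W_2\subset W_1+W_2$. It also contains the scalars on $W_1\cap W_2$, which act on the fibre through a power of $\chi_1\chi_3$ times a fixed character. As the Jacquet modules of $\pi$ have finitely many exponents, these orbits do not contribute. So $\pi$ has a nonzero form which transforms under $G_{W_1}\times G_{W_2}$ by $(\chi_1\chi_4)^{-1}\otimes(\chi_2\chi_3)^{-1}$, where $W=W_1\oplus W_2$.

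Filter $\pi$ by the rank of the characters $\xi:W_1\to W_2$ of the group $\Hom_D(W_2,W_1)$. Each graded piece is compactly induced from the stabilizer of $\xi$ in $G_{W_1}\times G_{W_2}$. If $\ker\xi\neq0$, a form on this piece gives a form on the Jacquet module of $\pi$ for the stabilizer of $\ker\xi$. The scalars on $\ker\xi$ act on it through a power of $\chi_1\chi_4$ times a fixed character, which is again excluded. So the piece of maximal rank contributes, and this gives a Shalika functional.

If $\phi$ is orthogonal and $b(\pi)=-1$, then $o(\pi)=1$ by \eqref{eq aux}. So $\pi$ has a Shalika functional and $b(\pi)=1$, a contradiction. If $\phi$ is symplectic, apply \eqref{eq aux} to $\JL(\pi)$, for which $b=1$. We find $o(\JL(\pi))=1$. So $\JL(\pi)$ has a Shalika functional. Hence so has $\pi$, and $b(\pi)=1$.
\end{proof}

\subsection{The local theorem}

\begin{thm}\label{thm disc}
The following assertions are equivalent:
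\begin{enumerate}
\item $o(\pi)=1$;
\item $\phi$ is symplectic and $\e(\pi,\tau)=(-1)^m$.
\end{enumerate}
When $F$ is $p$-adic, they hold if and only if $\pi$ is distinguished, and $\Hom_{G_W}(\pi\otimes\Sigma_W,\BC)$ is then a line.
\end{thm}
\begin{proof}
For $p$-adic $F$, Propositions \ref{prop poles} and \ref{prop converse} show that (1) is equivalent to distinction, and that it implies $\pi\simeq\pi^*$ and multiplicity one. For Archimedean $F$, assertion (1) implies $N=2$ and $\omega_\pi=\omega$, so that $\phi$ is symplectic. We may therefore assume that $N$ is even and $\pi\simeq\pi^*$, with $\phi$ symplectic if $F$ is Archimedean. Propositions \ref{prop parity} and \ref{prop sign} give
\[(-1)^{o(\pi)}=c(\phi)^{m+1}\,\e(\pi,\tau).\]
If $\phi$ is orthogonal, the right hand side is $1$ by Lemma \ref{lem root}. If $\phi$ is symplectic, it is $-1$ exactly when $\e(\pi,\tau)=(-1)^m$.
\end{proof}

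This proves Theorem \ref{thm local}, since a discrete series representation which is distinguished or symplectic has central character $\omega^n$, and hence is unitary.

\section{The case of number fields}\label{sec global}

\subsection{Normalized local integrals}

Put $Z_\pi^\natural(s)=\CL(s,\pi)^{-1}Z_\pi(s)$.

\begin{lem}\label{lem normalized}
Let $\pi=\pi_1\times\dots\times\pi_r$, where $\pi_i$ is a discrete series representation of $\GL_{m_i}(D)$ with exponent in $(-1/2,1/2)$. Then $Z_\pi^\natural(s)$ is holomorphic at $0$. Its order of vanishing there is the number of indices $i$ such that $\phi_{\pi_i}$ is symplectic and $\e(\pi_i,\tau)\neq(-1)^{m_i}$.
\end{lem}
\begin{proof}
For $\sigma,\sigma'$ as in Lemma \ref{lem R}, the operator
\[M^\natural_{\sigma,\sigma'}(s)=\frac{L(2s+1,\phi_\sigma\otimes\phi_{\sigma'}^\vee)}{L(2s,\phi_\sigma\otimes\phi_{\sigma'}^\vee)}\,M_{\sigma[s],\sigma'[-s]}\]
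differs from $R_{\sigma,\sigma'}(s)$ by a function which is holomorphic and nonzero at $0$. So it is invertible there. Proposition \ref{prop mult} remains true with $Z^\natural$ and $M^\natural$ in place of $Z$ and $M$. The orders therefore add, and we may assume $r=1$.

If the exponent is positive, both $\CL(s,\pi)$ and $Z_\pi(s)$ are holomorphic and nonzero at $0$, by Proposition \ref{prop poles} and \eqref{eq nonzero}. If it is negative, we reduce to the positive case: by Theorem \ref{thm fe} and \eqref{eq GammaL}, $Z^\natural_\pi(s)$ equals $Z^\natural_{\pi^*}(-s)\circ M^\natural_{\pi,\pi^*}(s)$ up to an exponential factor. If it is zero, $\CL(s,\pi)$ has a simple pole at $0$ when $\phi_\pi$ is symplectic, and is otherwise finite and nonzero. We conclude by Theorem \ref{thm disc}.
\end{proof}

\subsection{A Maass-Selberg relation}

We use the notation of Theorem \ref{thm global}, with $G=G_W$ and $V=W\oplus W'$. Since $\JL(\Pi)$ is cuspidal, each $\Pi_v$ is as in Lemma \ref{lem normalized} (see \cite{Ba}). Take $K$-finite vectors $f\in\Pi\times\Pi$ and $\varphi\in\Sigma_V$. Let $Z(s,f\otimes\varphi)$ be the middle integral in \eqref{eq unfold}. If $\Pi\not\simeq\Pi^*$ it is zero, because $\langle\ \rangle$ vanishes on $\Pi\otimes\Pi$. If $\Pi\simeq\Pi^*$, then by \eqref{eq unr} and Proposition \ref{prop shalika} (3),
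\begin{equation}\label{eq euler}Z(s)=\CL(s,\Pi)\bigotimes_vZ^\natural_{\Pi_v}(s),\end{equation}
where $\CL(s,\Pi)$ is formed with complete $L$-functions. Define $\Lambda(\CP\otimes\CP)$ as in the local case, with the constant term of Fact \ref{fct global} in place of $p$. Taking $f$ with small support at finitely many places, we see that it is nonzero exactly when $\CP$ is.

\begin{prop}\label{prop MS}
The family $Z(s)$ has at most a simple pole at $0$, and $\mathrm{Res}_{s=0}Z(s)\doteq-\Lambda(\CP\otimes\CP)$.
\end{prop}
\begin{proof}
Let $M(s)$ be the global intertwining operator on $\Pi\times\Pi$. By the Rankin-Selberg functional equation, on vectors unramified outside a large finite set $S$ we have
\[M(s)\doteq\frac{L^S(1-2s,\Pi\times\Pi^\vee)}{L^S(1+2s,\Pi\times\Pi^\vee)}\bigotimes_{v\in S}R_{\Pi_v,\Pi_v}(s).\]
The quotient tends to $-1$ as $s\to0$. By Lemma \ref{lem R} (3), $M(0)$ is a negative scalar. It is unitary, so $M(0)=-1$.

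Let $y$ be the function $\diag(g_1,g_2)\mapsto\nu(g_1)/\nu(g_2)$, extended to $G_V(\BA)$ by the Iwasawa decomposition. Let $\CE^T(s,f)$ be Arthur's truncation of the Eisenstein series at a large height $T$ (see \cite{Ar}). It is rapidly decreasing, and its integral $I(s)$ against $\varphi$ over $\BA^\times G_V(k)\backslash G_V(\BA)$ is meromorphic in $s$ and holomorphic at $0$. For $\Re s$ large, $\CE^T(s,f)$ is the sum over $P(k)\backslash G_V(k)$ of
\[\Phi_s=\mathbf 1_{y\leq T}\,f_s-\mathbf 1_{y>T}\,M(s)f_s.\]
Unfold, and expand the constant term of $\varphi$ along $U$ in its Fourier coefficients $\varphi_\xi$ along $\wt U$. This gives
\[I(s)=\int_{\BA^\times M(k)U(\BA)\backslash G_V(\BA)}\Phi_s(g)\sum_{\xi\in\CA}\varphi_\xi(g)\,dg.\]
Everything converges absolutely for $\Re s$ large, since $\Pi$ is cuspidal and $\sum|\varphi_\xi|$ has moderate growth. There are three kinds of terms.

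The term $\xi=0$ is computed by Fact \ref{fct global}. For some constant $c>0$, it equals
\[\frac cs\,\Lambda(\CP\otimes\CP)\big((T^sf-T^{-s}M(s)f)\otimes\varphi\big).\]
Its residue at $0$ is $2c\,\Lambda(\CP\otimes\CP)(f\otimes\varphi)$.

Suppose that $\xi:W\to W'$ is neither zero nor invertible. Its stabilizer in $M$ contains the unipotent radical $U_\xi$ of the parabolic subgroup of $G_W$ fixing $\ker\xi$. Expand $\varphi_\xi$ along $\wt U_\xi$. The non constant terms vanish, by Proposition \ref{prop shalika} (2) applied at a finite place to the flag $\ker\xi\subset W\subset V$. So $\varphi_\xi$ is left $U_\xi(\BA)$-invariant. As $\Pi$ is cuspidal, the orbit of $\xi$ contributes zero.

The invertible $\xi$ form one orbit, with stabilizer $G_W^\Delta$. They contribute
\[Z(s,f\otimes\varphi)-\int_{y>T}\big(f_s+M(s)f_s\big)(g)\sum_{\xi\in\CA^\times}\varphi_\xi(g)\,dg.\]
Integration by parts along $\wt U$ shows that the last sum decays faster than any power of $y$ as $y\to\infty$, with moderate growth in the other variables. So the last integral is holomorphic wherever $M(s)$ is, in particular at $0$.

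Since $I(s)$ is holomorphic at $0$, the result follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm global}}

If $\Pi\not\simeq\Pi^*$, then $Z(s)=0$, so $\CP=0$ by Proposition \ref{prop MS}. If $\Pi\simeq\Pi^*$, then \eqref{eq euler}, Lemma \ref{lem normalized} and Proposition \ref{prop MS} apply.

The twisted exterior and symmetric square $L$-functions do not vanish at $s=1$ (\cite{Sh2}). Their product $L(s,\Pi\times\Pi\omega^{-1})$ has a pole there exactly when $\Pi\simeq\Pi^*$, and this pole is simple. So condition (1) fails in the first case, and the theorem holds there.

In the second case, exactly one of these two $L$-functions has a pole at $1$. By its functional equation, the exterior square $L$-function has the same order at $0$ as at $1$. Moreover $L(s,\Pi\times\As(\tau))$ is holomorphic at $1/2$. Hence $\CL(s,\Pi)$ has at most a simple pole at $0$, and it has one if and only if (1) and (2) hold. We obtain
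\begin{equation}\label{eq formula}
\Lambda(\CP\otimes\CP)\doteq-\frac{L(\frac12,\Pi\times\As(\tau))\ \mathrm{Res}_{s=0}L(s,\Pi,\wedge^2\otimes\omega^{-1})}{L(1,\Pi,\Sym^2\otimes\omega^{-1})}\ \bigotimes_vZ^\natural_{\Pi_v}(0).
\end{equation}
By Lemma \ref{lem normalized}, the tensor product is nonzero if and only if (3) holds. Therefore $\CP\neq0$ if and only if (1), (2) and (3) hold.\qed

\end{document}
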